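\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\kn}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\old}{{\rm old}}
\newcommand{\new}{{\rm new}}

\title{On Landau Damping near Travelling BGK Waves\\ of the Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
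We prove nonlinear Landau damping towards spatially inhomogeneous travelling waves for the one-dimensional periodic Vlasov--Poisson system. The background is a compactly supported homogeneous state with a single undamped plasma wave, whose phase velocity lies outside the support. Every small perturbation of Gevrey index $\si<3/2$, supported away from this velocity, converges to a Bernstein--Greene--Kruskal wave. The field converges uniformly and the distribution function weakly. In particular, the small waves which bifurcate from the background are asymptotically stable. The proof adapts a scheme from the theory of solitons: we freeze the dynamics at the limiting wave, remove the null root space by modulation, and show that the remaining component decays.
\end{abstract}

\section{Introduction}

A collisionless plasma can relax without any dissipation. The simplest model for this effect is the Vlasov--Poisson system
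\begin{equation}\label{VP}
\pa_tf+v\pa_xf+E\pa_vf=0,\qquad \pa_xE=\Pi\int f\,dv,\qquad \int_\T E\,dx=0.
\end{equation}
Here $x\in\T=\R/2\pi\mathbb Z$, $v\in\R$, and $\Pi$ subtracts the mean value in $x$. Mouhot and Villani \cite{MV} proved that the field of a small and very regular perturbation of a Penrose stable homogeneous state tends to zero. Their theorem was simplified and sharpened in \cite{BMM,GNR,IPWW}.

The system also has travelling waves with a nonzero field, found by Bohm and Gross \cite{BG} and by Bernstein, Greene and Kruskal \cite{BGK}. These BGK waves are expected to be the final states when the field does not die out. Whether Landau damping occurs near such a wave is a long-standing question, see the discussions in \cite{MV,LZ}. We answer it affirmatively for small waves without trapped particles,
\begin{equation}\label{wave}
f=F\bigl(\tfrac12(v-c)^2+\varphi(x-ct)\bigr)\mathbf 1_{v>c},\qquad E=-\varphi'(x-ct).
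\end{equation}
Our main result is the asymptotics
\[
E(t,x)\sim-\varphi'(x-ct),\qquad t\to+\infty,
\]
for solutions which start near a homogeneous state $\mu(v)$. The speed $c$, the potential $\varphi$ and the profile $F$ depend on the solution.

We assume that
\begin{equation}\label{mu}
\mu\ge0\ \text{ is of Gevrey class }\si\in(1,3/2),\qquad \operatorname{supp}\mu\subset[v_-,v_+].
\end{equation}
Put $D(z)=\int\mu'(v)(v-z)^{-1}dv$ for $\operatorname{Im}z>0$, and extend $D$ to the real axis by continuity. We require that there be exactly one undamped wave:
\begin{equation}\label{W}
\begin{gathered}
\text{the only solution of } D(z)=k^2,\ \ k=1,2,\dots,\ \ \operatorname{Im}z\ge0,\\
\text{is } k=1,\ z=c_0,\ \text{ where } c_0 \text{ is real and } c_0<v_-.
\end{gathered}
\end{equation}
Note that $D'(c_0)>0$, since $D(z)=\int\mu(v)(v-z)^{-2}dv$ for $z<v_-$.

\begin{remark}\label{ex}
Condition \eqref{W} is easy to check for a single hump. Let $\mu'>0$ on $(v_-,v_0)$ and $\mu'<0$ on $(v_0,v_+)$. There are no roots with $\operatorname{Im}z>0$, because
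\[
\operatorname{Im}[(z-v_0)D(z)]=\operatorname{Im}z\int\frac{(v-v_0)\mu'(v)}{|v-z|^2}\,dv<0.
\]
There are none in $(v_-,v_+)$, because $\operatorname{Im}D=\pi\mu'$ by the Plemelj formula, and $D(v_0)<0$. On each side of this interval $D$ is monotone. Hence \eqref{W} holds if $D(v_+)<1<D(v_-)<4$. For an example, take a hump whose mass is concentrated near a point in the left half of the interval, and multiply it by a suitable constant.
\end{remark}

The earlier work on inhomogeneous states falls into two groups.

\smallskip\noindent
A. \emph{Instability and linear theory.} Unstable BGK waves were found in \cite{GS,Lin}, and spectrally stable ones in \cite{GL}. Linear damping near inhomogeneous states of various Vlasov models was studied in \cite{Des,FHR,HM,HRSS}.

\smallskip\noindent
B. \emph{Nonlinear damping.} The closest result known to us is that of Chaturvedi and Luk \cite{CL}. They prove phase mixing in an external Kepler potential on a long but finite time interval. For the Euler equations, damping for all times is known near monotone shear flows \cite{IJ,MZ}, under support assumptions similar to ours. There the limit does not depend on the periodic variable. To our knowledge, nonlinear asymptotic stability has not been proved for any BGK wave with a nonzero field.

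\smallskip
Our strategy comes from the work of Imaikin, Komech and Vainberg \cite{IKV} on a particle coupled to the Klein--Gordon field, which builds on \cite{SW,BP}. There the linearization is frozen at a late soliton, the continuous spectrum is handled by the Plemelj formula, and the secular solutions are removed by modulation. Remark \ref{ex} is the counterpart of their use of energy positivity and of the Wiener condition. The kinetic problem has two further difficulties. The nonlinearity produces plasma echoes. Moreover, the limiting wave couples all spatial harmonics, so the Fourier weights of \cite{MV,BMM} are not adapted to the linear dynamics. We proceed as follows.

\smallskip
I. We freeze the speed and the potential at $t=\infty$. All particles overtake the wave, so $x$ can serve as the evolution variable, as is customary in beam physics. Then only time derivatives of the field are needed.

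II. We measure these derivatives in a Gevrey norm whose radius grows like $t^{1-\delta}$. The norm is propagated by a dilation of the time and of the inverse velocity. The relative radius $t^{-\delta}$ decreases, and this loss absorbs the echoes. The exchange of regularity for the control of echoes is an idea of \cite{MV}.

III. The neutral directions are described by a $2\times2$ matrix, which is nilpotent on a true wave. We build its secular solutions into an ansatz for the field.

IV. The decaying component and the limiting wave are found together by a fixed point theorem.

\begin{remark}
We do not treat waves of large amplitude, waves with trapped particles, or perturbations of a longer period. We do not claim that the index $3/2$ is optimal.
\end{remark}

Section 2 states the results. Sections 3 and 4 contain the linear theory. In Section 5 we introduce the ansatz and state the main estimate, from which Section 6 derives the results. The estimate is proved in Sections 7 and 8. The Appendix treats the local theory.

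\section{Main Results}

\subsection{Existence of Dynamics}

For $\ell>0$ set $\|g\|_\ell=\sup_\alpha\ell^{|\alpha|}|\alpha|!^{-\si}\sup|\pa^\alpha g|$. We consider initial data $f_0$ with
\begin{equation}\label{data}
\operatorname{supp}f_0\subset\T\times[v_-,v_+],\qquad \ve:=\|f_0-\mu\|_\ell\ll1.
\end{equation}
The interval $[v_-,v_+]$ may be larger than the support of $\mu$. It is classical that smooth compactly supported data give a global smooth solution of \eqref{VP}, see \cite{CK}. The following standard fact is proved in the Appendix.

\begin{pro}\label{local}
For $0\le t\le1$, the functions $f-\mu$ and $E$, considered as functions of $(t,x,v)$, have norms $\|\cdot\|_{\ell_1}$ at most $C\ve$. Here $\ell_1>0$ does not depend on $\ve$.
\end{pro}

\subsection{Travelling Waves and Main Result}

A \emph{profile} is a continuous function $F(H)$ supported in a fixed compact interval of $(0,\infty)$, whose interior contains the points $\frac12(v_\pm-c_0)^2$. For example, $F^c(H)=\mu(c+\sqrt{2H})$ is a profile if $c$ is close to $c_0$. Formula \eqref{wave} with a small $\varphi$ gives a solution if
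\begin{equation}\label{stat}
\varphi''+\Pi n_F(\varphi)=0,\qquad n_F(\varphi):=\int\frac{F(H)\,dH}{\sqrt{2(H-\varphi)}}.
\end{equation}
The function $n_F$ is analytic near zero, and $n_{F^c}'(0)=D(c)$.

Let $X$ be the space of real continuous functions on $\T$ with zero mean. Let $P$ be the Fourier projection onto $X_1=\operatorname{span}(\cos x,\sin x)$.

\begin{lemma}\label{LS}
Let $F$ be uniformly close to $F^{c_0}$, and let $a\in\R$ be small. Then there is a unique small $\phi\in X$ with $P\phi=a\cos x$ and $(I-P)(\phi''+\Pi n_F(\phi))=0$. It is even, $\phi=a\cos x+O(a^2)$, and
\[
\phi''+\Pi n_F(\phi)=a\,\Phi(a,F)\cos x,\qquad \Phi(a,F)=n_F'(0)-1+O(a),
\]
where $\Phi$ is continuous.
\end{lemma}
\begin{proof}
Integrate the equation twice. Its linearization on $\ker P$ is the multiplier $1-n_F'(0)k^{-2}$, $|k|\ge2$. This is invertible because $n_F'(0)$ is close to $1$. The implicit function theorem gives $\phi$, analytic in $a$, and uniqueness implies that $\phi$ is even. It remains to expand in $a$.
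\end{proof}

\begin{theorem}\label{main}
Let \eqref{mu} and \eqref{W} hold, and let $\ell>0$, $N\ge10$. Then there are $\ve_0,C>0$ with the following property. For all data \eqref{data} with $\ve\le\ve_0$, there is a travelling wave \eqref{wave} with parameters $(c,\varphi,F_\infty)$ such that $|c-c_0|+\|\varphi\|_{C^1}\le C\ve$ and
\begin{align}
\|E(t,\cdot)+\varphi'(\cdot-ct)\|_\infty&\le C\ve(1+t)^{1-N},\label{asE}\\
\|f(t)-f_\infty(t)\|_\infty&\le C\ve(1+t)^{4-N},\qquad t\ge0.\label{asf}
\end{align}
Here $f_\infty$ solves the linear Vlasov equation in the field $-\varphi'(x-ct)$. Moreover,
\[
f(t,x+ct,c+w)\rightharpoonup F_\infty(\tfrac12w^2+\varphi(x))\mathbf 1_{w>0}\quad\text{in }L^2(\T\times\R),\qquad t\to\infty.
\]
\end{theorem}

\begin{cor}\label{stab}
Let in addition $\operatorname{supp}\mu\subset(v_-,v_+)$, and let $\ell$ be small. For every small $a>0$ there is a wave $(c_a,\varphi_a,F^{c_a})$ with $\varphi_a=a\cos x+O(a^2)$, and it is asymptotically stable. Namely, let $\eta>0$, and let $f_0$ be supported in $\T\times[v_-,v_+]$ and close enough to this wave in $\|\cdot\|_\ell$. Then Theorem \ref{main} applies, and
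\[
|c-c_a|+\|\varphi-\varphi_a\|_{C^1}+\|F_\infty-F^{c_a}\|_\infty\le\eta.
\]
\end{cor}

\section{Linearization at the Homogeneous State}

\subsection{Gevrey Norms}

For a smooth function $g$ of $h\in\R$ or $h\in\R^2$, defined near $h=0$, put
\[
\|g\|=\sum_\alpha\frac{|\pa^\alpha g(0)|}{\alpha!\,|\alpha|!^{\si-1}},\qquad g^\circ=g-g(0).
\]
The Taylor series of finite norm form a Banach algebra $\cA$. We have $(n_1+\dots+n_k)!\ge k!\,n_1!\cdots n_k!$ if all $n_i\ge1$. Hence
\begin{equation}\label{prod}
\|g_1^\circ\cdots g_k^\circ\|\le k!^{1-\si}\|g_1^\circ\|\cdots\|g_k^\circ\|.
\end{equation}
By Taylor expansion, for a smooth function $\Psi$ of one or two variables,
\begin{equation}\label{comp}
\|\Psi(g)\|\le\sum_\alpha\frac{|\pa^\alpha\Psi(g(0))|\,\varrho^{|\alpha|}}{\alpha!\,|\alpha|!^{\si-1}}\qquad\text{if all }\|g_i^\circ\|\le\varrho.
\end{equation}
If all $\|g_i^\circ\|\le\varrho/2$, the same bound holds for the derivatives of $\Psi$ of order $j$, with an additional factor $C_j\varrho^{-j}$. These inequalities remain true when the norm $\|\cdot\|$ is truncated at a finite order. All continuity arguments below are made for truncated norms, with constants independent of the truncation.

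Since $\si<3/2$, we can fix $\delta\in(0,1/6]$ such that
\begin{equation}\label{delta}
\delta+5\,\frac{\si-1}{\si+1}<1.
\end{equation}
Put $\lam=\lam(t)=\lam_0t^{-\delta}$, $R(t)=t\lam(t)$ and $\theta=1+\lam h$. The constant $\lam_0>0$ is chosen small compared with the Gevrey radii of the given functions, including $\ell_1$. Our basic norm is
\[
[u](t)=\sup_x\|u(\theta t,x)\|=\sup_x\sum_{n\ge0}\frac{R(t)^n}{n!^\si}|\pa_t^nu(t,x)|.
\]
Clearly,
\begin{equation}\label{prim}
[u](t)\le\sup_x|u(t,x)|+R(t)[\pa_tu](t).
\end{equation}
For $u$ vanishing when $t\le2$, and for a kernel $K(\tau,x,x')$, write
\begin{gather*}
(K*u)(t,x)=\int_0^\infty\!\!\int_\T K(\tau,x,x')u(t-\tau,x')\,dx'd\tau,\\
\kn K(\tau)=\sup_x\int_\T\|\theta K(\theta\tau,x,x')\|\,dx'.
\end{gather*}
Replace $(t,\tau)$ by $(\theta t,\theta\tau)$. Since $\lam(t)s\le R(s)$ for $s\le t$, we get
\begin{equation}\label{conv}
[K*u](t)\le\int_0^{t-2}\kn K(\tau)\,[u](t-\tau)\,d\tau.
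\end{equation}

\subsection{The Resolvent}

In the frame moving with speed $c_0$, the linear response of $\mu$ has the kernel
\[
K_0(\tau)e^{ikx}=\tau\int\mu(c_0+w)e^{ik(x-w\tau)}dw,\qquad k\ne0.
\]

\begin{lemma}\label{res}
The equation $u+K_0*u=q$ has the solution
\[
u=q+W*q+\Gamma\int_0^tq\,ds,\qquad \Gamma=D'(c_0)^{-1}\pa_xP.
\]
Here $W(\tau)$ is a Fourier multiplier, and $\|\theta W_k(\theta\tau)\|\le C_j|k|^{-1}(1+|k|\tau)^{-j}$ for all $j$.
\end{lemma}
\begin{proof}
The Laplace transform turns the left hand side into multiplication by $d_k(z)=1-k^{-2}D(c_0+z)$. Here $z=i\omega/k$, $\omega$ is the Laplace variable, and $D(\bar z)=\overline{D(z)}$. By \eqref{W}, the function $1/d_k-1$ is analytic off the cut $[v_--c_0,v_+-c_0]$, except for a simple pole at $z=0$ when $|k|=1$. It vanishes at infinity, and $|d_k|$ is bounded below on the cut uniformly in $k$. The Cauchy and Plemelj formulas give
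\[
\frac1{d_k(z)}-1=\int\frac{\nu_k(w)\,dw}{w-z}-\frac{\mathbf 1_{|k|=1}}{D'(c_0)z},\qquad \nu_k(w)=\frac{\mu'(c_0+w)}{k^2|d_k(w+i0)|^2}.
\]
The pole produces $\Gamma$, and the integral produces $W_k(\tau)=ik\int\nu_k(w)e^{-ikw\tau}dw$. The functions $k^2\nu_k$ have a fixed compact support and are uniformly Gevrey. Finally, $\theta W_k(\theta\tau)=ik\int\nu_k(w/\theta)e^{-ikw\tau}dw$, and we integrate by parts $j$ times.
\end{proof}

By \eqref{conv}, convolution with $W$ preserves a bound $[q](t)\le t^{-N-2}$ up to a constant factor.

\section{Linearization on a Travelling Wave}

From now on $r$ is a small parameter, $|c-c_0|\le\sqrt r$, and $\varphi\in X$ satisfies $\|\varphi\|_{C^1}\le Cr$. We work in the frame moving with speed $c$ and put $w=v-c$. Unless stated otherwise, we do not assume \eqref{stat}.

\subsection{Frozen Form of the Dynamics}

For $w$ in a compact interval of $(0,\infty)$ we use the energy $H=\frac12w^2+\varphi(x)$ as a coordinate. Define
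\[
p=\frac1{2\pi}\int_\T\frac{dx}{w(x,H)},\qquad \kappa(p)=\frac{dp}{dH}<0,\qquad b(x,p)=\int_0^x\Bigl(\frac1{w(x',H)}-p\Bigr)dx'.
\]
Thus $p$ is the inverse mean velocity. We regard functions of $H$ also as functions of $p$. All relevant values of $p$ lie in a fixed interval $[p_-,p_+]\subset(0,\infty)$. The functions $b$ and $\pa_xb$ are periodic in $x$. They are analytic in $p$, and of size $O(r)$, in a fixed complex neighborhood of this interval.

Write $E=-\varphi'+e$. The Vlasov operator, divided by $w$, becomes
\begin{equation}\label{L}
\pa_x+(p+\pa_xb)\pa_t+e(t,x)\pa_H,
\end{equation}
and the current is $j=\int wf\,dw=\int f\,dH$. We shall also replace $t$ by $y=(t-b(x,p))/p$. In the variables $(x,y,p)$ the operator \eqref{L} reads
\begin{equation}\label{Ly}
\pa_x+\pa_y+e\,\pa_H,\qquad \pa_H=\kappa\Bigl(\pa_p-\frac{y+\pa_pb}{p}\,\pa_y\Bigr).
\end{equation}
Here and below $\pa_H$ is taken at fixed $(t,x)$. For functions of $(y,p)$ we use the pointwise norm
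\[
|g|_\Lambda=\|g(y+\Lambda h_1,p+\Lambda h_2)\|,\qquad \Lambda=4p_+\lam.
\]

When $e=0$, a particle goes from $x-z$ to $x$ in the time
\begin{equation}\label{tau}
\tau=pz+b(x,p)-b(x',p),\qquad x'=x-z.
\end{equation}
Let $\hat p$ denote the root $p$ of this equation. Let $e$ vanish for $t\le2$. Integrating by parts and passing from $H$ to $\tau$, we find the linear response of a profile $F$:
\begin{equation}\label{resp}
-\int\!\!\int_0^\infty F'(H)\,e(t-\tau,x-z)\,dz\,dH=K_F*\pa_te,\qquad K_F(\tau,x,x')=\sum_{z}F(\hat p).
\end{equation}
The sum runs over $z>0$ with $z\equiv x-x'$ modulo $2\pi$. For $\varphi=0$ and $F=F^{c_0}$ this is the kernel $K_0$.

We always apply $K_F$ to functions of zero mean and then apply $\Pi$, which we omit from the notation. So we may discard from a kernel any function of $(\tau,x)$ and any function of $(\tau,x')$.

\begin{lemma}\label{ker}
Let $|\pa_p^i(F-F^c)|_\Lambda\le Cr$ for $i\le5$. Then
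\[
\kn{K_0}(\tau)\le C(1+\tau)^{-4},\qquad \kn{K_F-K_0}(\tau)\le C\sqrt r\,(1+\tau)^{-4}.
\]
Moreover, $\kn{K_F}(\tau)+\kn{K_0}(\tau)\le C_i\,\tau(\lam\tau)^{-i}$ for $\tau\ge1$ and all $i\ge2$.
\end{lemma}
\begin{proof}
On the support of $F(\hat p)$ we have $z\asymp\tau$ and $(b(x,p)-b(x',p))/z=O(r)$. Hence $\hat p=\tau/z+O(r)$, analytically in $\tau/z$. After the substitution $\tau\to\theta\tau$ we have $\|\hat p^\circ\|\le\Lambda/2$. By \eqref{comp} and the mean value theorem,
\[
Z:=\theta F(\hat p)-\theta\mu\bigl(c_0+z/(\theta\tau)\bigr)=O(\sqrt r)\quad\text{in }\cA.
\]
This settles the case $\tau\le1$.

For $\tau\ge1$, fix $x,x'$ and let $z$ vary freely in the first equation \eqref{tau}. Each derivative in $z$ gains a factor $\tau^{-1}$, so $\|\pa_z^5Z\|\le C\sqrt r\,\tau^{-5}$. The derivatives of order $i$ of the two terms of $Z$ are $O((\lam\tau)^{-i})$ and $O(\tau^{-i})$, respectively. By the Poisson summation formula, the sum of such a function over $z\in x-x'+2\pi\mathbb Z$ differs from $(2\pi)^{-1}$ times its integral by at most $C$ times the $L^1$ norm of its derivative of order $i\ge2$. Substitute $z=(\tau-b(x,p)+b(x',p))/p$ in $\int F(\hat p)\,dz$. This shows that the integral is a function of $(\tau,x)$ plus a function of $x'$, so it can be discarded.
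\end{proof}

\subsection{The Null Root Space}

Let $A(\omega)=I+\int_0^\infty e^{-\omega\tau}K_F(\tau)\,d\tau$. A field $e(x)e^{\omega t}$ with $e\in X$ and $\omega>0$ has the linear response $ge^{\omega t}$, where $(w\pa_x+\omega)g=-weF'$. Formula \eqref{resp} and the continuity equation give
\begin{equation}\label{A}
\pa_x(A(\omega)-I)e=-\int g\,\frac{dH}w,\qquad g=-F'(H)(w\pa_x+\omega)^{-1}(we).
\end{equation}
For fixed $H$, the operator $w\pa_x$ is invertible on functions with zero mean with respect to $dx/w$, and $we$ is such a function. Hence $A(\omega)-I:X\to C^1$ is analytic near $\omega=0$. It depends in a locally Lipschitz way on $(F,\varphi)\in C^1\times X$.

Put $A_0=A(0)$ and $A_1=A'(0)$. In the homogeneous case $(F,\varphi)=(F^{c_0},0)$, the operator $A_0$ is the multiplier $1-k^{-2}$, and $A_1$ is invertible on $X_1$.

\begin{lemma}\label{root}
Let $\|F-F^{c_0}\|_{C^1}\le C\sqrt r$.

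i) There is a unique pair of linear maps $V:X_1\to X$, $M:X_1\to X_1$ near $(I,0)$ such that
\begin{equation}\label{VM}
PV=I,\qquad A_0V+A_1VM=0.
\end{equation}
It depends continuously on $(F,\varphi)$. Moreover, $\|V-I\|+\|M\|\le C\sqrt r$, and the norm of $V:X_1\to{\rm Lip}(\T)$ is at most a fixed constant $C_1$.

ii) Let \eqref{stat} hold, and let $\Phi(a,F)=0$, where $a=\|P\varphi\|_\infty$. Then $M^2=0$.
\end{lemma}
\begin{proof}
i) The map
\begin{equation}\label{iso}
\ker P\times X_1\ni(e^\perp,\xi)\mapsto A_0e^\perp+A_1V\xi\in X
\end{equation}
is an isomorphism in the homogeneous case with $V=I$, and hence also nearby. So the implicit function theorem applies. The last bound follows from $V=(I-A_0)V-A_1VM$.

ii) By Lemma \ref{LS}, we may assume after a translation that $\varphi$ is even. Let $Je(x)=-e(-x)$. Then $JA(\omega)=A(-\omega)J$ by \eqref{A}. Therefore $(JVJ,-JMJ)$ also solves \eqref{VM}. By uniqueness $M=-JMJ$, so $\operatorname{tr}M=0$.

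Next, $A_0$ has a nonzero null vector $e$. If $\varphi\ne0$, take $e=-\varphi''$. Then $g=F'\varphi'$ at $\omega=0$, and $\pa_xA_0e=-(\varphi''+n_F(\varphi))'=0$. If $\varphi=0$, then $n_F'(0)=1$ and we take $e=\cos x$.

Write $e=V\xi+e^\perp$ with $\xi=Pe$. Then $A_0e^\perp-A_1VM\xi=0$. Since \eqref{iso} is an isomorphism, $e^\perp=0$ and $M\xi=0$. Thus $\xi\ne0$ and $\det M=0$. A $2\times2$ matrix with zero trace and zero determinant has square zero.
\end{proof}

\section{Modulation Ansatz}

Let $\chi$ be a Gevrey function with $\chi(t)=0$ for $t\le1$ and $\chi(t)=1$ for $t\ge2$. Put $\chi_0(t)=\chi(t-1)$ and $\psi=\chi_0'$. Thus $\psi$ is supported in $[2,3]$ and has integral one.

We first replace the initial condition by a source. Let $(f^\flat,E^\flat)$ be the solution of \eqref{VP} with $f^\flat=f_0$ at time $t=2$. Put $f=\mu+\chi_0(f^\flat-\mu)$ and $E=\chi_0E^\flat$. This pair coincides with the solution for $t\ge3$ and satisfies the Poisson equation for all $t$. In the moving frame,
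\begin{equation}\label{forced}
\pa_tf+w\pa_xf+E\pa_wf=\Sigma_0,\qquad f=\mu(c+w)\ \text{ for }t\le2,
\end{equation}
where $\Sigma_0=\psi(f^\flat-\mu)+(\chi_0^2-\chi_0)E^\flat\pa_w(f^\flat-\mu)$. We have $\Pi\int\Sigma_0\,dw=\pa_xj_0$ with $j_0=\psi E^\flat$. By Proposition \ref{local}, $\Sigma_0$ and $j_0$ are Gevrey functions of size $O(\ve)$, supported in $2\le t\le3$. From now on we regard them as given. By the continuity equation, the Poisson equation is equivalent to
\begin{equation}\label{Amp}
u+\Pi j=j_0,\qquad u:=\pa_tE.
\end{equation}

Now let $\ve\le r$, and let $u$ be any continuous $X$-valued function, smooth in $t$, such that
\begin{equation}\label{u}
u=0\ \text{ for }t\le2,\qquad [u](t)\le Crt^{-N}.
\end{equation}
Put $E=\int_0^tu\,ds$. We freeze the potential at infinity, that is, we define $\varphi\in X$ by $-\varphi'=E(\infty)$. Then \eqref{prim} gives
\begin{equation}\label{e}
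[e](t)\le Crt^{1-N},\qquad t\ge1.
\end{equation}
Solve the linear equation \eqref{forced} along the characteristics of \eqref{L}. For $t\ge1$ the energy changes along them by $O(r)$. Hence the solution $f$ is of class $C^1$, and its support stays in the region where our coordinates are defined.

\begin{lemma}\label{scat}
There is a function $G_\infty$, $2\pi$-periodic in its first argument, such that $\|G_\infty\|_{C^5}\le Cr$ and
\[
|f-F^c(H)-G_\infty(y-x,p)|\le Crt^{4-N},\qquad t\ge2.
\]
\end{lemma}

The proof is given in Section 7. Let $F_\infty$ be $F^c$ plus the mean of $G_\infty$ in its first argument. Below, $A_0$ and $A_1$ are the operators associated with $(F_\infty,\varphi)$.

\begin{definition}
The set $\cB$ consists of all $(q,c,V,M)$ with the following properties. The function $q$ is continuous with values in $X$, is smooth in $t$, vanishes for $t\le2$, and
\[
\int_0^\infty Pq\,dt=0,\qquad [q](t)\le rt^{-N-2}.
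\]
Furthermore, $|c-c_0|\le\sqrt r$, $PV=I$, $\|V-I\|+\|M\|\le r^{1/3}$, and $\|V\|_{X_1\to{\rm Lip}}\le C_1$.
\end{definition}

To a point of $\cB$ we assign the field with
\begin{equation}\label{ans}
\begin{gathered}
u=q+W*q+V(\xi_1+M\xi_2),\\
\xi_1=\Gamma\int_0^tq\,ds,\qquad \xi_2=\int_0^t\Bigl(\xi_1-\psi\int_0^\infty\xi_1\Bigr)ds.
\end{gathered}
\end{equation}
By \eqref{prim}, $[\xi_1]\le Crt^{-N-1}$ and $[\xi_2]\le Crt^{-N}$. Hence \eqref{u} holds. The secular terms decay more slowly than $q$, and we collect their contribution in
\[
m=(A_0V+A_1VM)\xi_1+A_0VM\xi_2,\qquad \tilde m=m-\psi\int_0^\infty m\,dt.
\]
Note that $m=0$ if \eqref{VM} holds and $M^2=0$. Our main estimate concerns the remainder
\[
\cR=u+\Pi j-j_0-\tilde m-q,
\]
which vanishes for $t\le2$.

\begin{pro}\label{key}
For every $\eta>0$ there are $r_\eta,C_\eta>0$ such that, for $\ve\le r\le r_\eta$ and all points of $\cB$,
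\[
[\cR](t)\le(\eta r+C_\eta\ve)\,t^{-N-2},\qquad t\ge2.
\]
\end{pro}

\section{Wave Asymptotics}

In this section we take Lemma \ref{scat} and Proposition \ref{key} for granted.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step i)} Map a point of $\cB$ to $(\hat q,\hat c,\hat V,\hat M)$, where
\[
\hat q=-\cR+\psi\int_0^\infty P\cR\,dt,\qquad \hat c=c-\frac{\Phi(\|P\varphi\|_\infty,F_\infty)}{D'(c_0)},
\]
and $(\hat V,\hat M)$ is given by Lemma \ref{root} i) for $(F_\infty,\varphi)$.

Choose $\eta$ small, and then $r=C_2\ve$ with $C_2$ large. For small $\ve$, Proposition \ref{key} gives $[\hat q]\le rt^{-N-2}$. Further, $\Phi=D(c)-1+O(r)$, so $\hat c=c_0+O(r)$. Hence $\cB$ is mapped into itself.

The set $\cB$ is convex, and it is closed for locally uniform convergence of $q$ and norm convergence of the other components. The map is continuous in this topology. Indeed, the uniform bounds imply that $u$ and its time derivatives converge, and so does $\varphi$. Then $f$ converges on bounded time intervals. By Lemma \ref{scat} and interpolation, $F_\infty$ converges in $C^1$.

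The image is relatively compact. To see this, note that $q$ cancels in $u-q$. The function $W*q$ is equicontinuous in $x$, since its Fourier coefficients are $O(k^{-2})$. The remaining terms of $\cR$ are uniformly Lipschitz in $x$ on bounded time intervals. Equicontinuity in $t$ follows from the bound on $[\cR]$.

By the Schauder--Tychonoff theorem there is a fixed point. At this point \eqref{VM} holds, $\Phi=0$, and
\begin{equation}\label{defect}
u+\Pi j-j_0=\tilde m+\psi\zeta\qquad\text{with some }\zeta\in X_1.
\end{equation}

\emph{Step ii)} We show that the right hand side vanishes. By Lemma \ref{scat} and the Riemann--Lebesgue lemma in the variable $1/p$, the function $f$ converges weakly to $F_\infty(H)$. Hence the density converges to $n_{F_\infty}(\varphi)$. Differentiate \eqref{defect} in $x$, use the continuity equation, and integrate over all times. Since $\tilde m$ has zero integral, we obtain
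\[
\varphi''+\Pi n_{F_\infty}(\varphi)=-\zeta'\in X_1.
\]
Thus $\varphi$ is a translate of the function $\phi$ of Lemma \ref{LS}. Now $\Phi=0$ gives $\zeta=0$, so \eqref{stat} holds. Lemma \ref{root} ii) implies $M^2=0$, and therefore $\tilde m=0$.

\emph{Step iii)} We have constructed a $C^1$ solution of \eqref{forced} coupled to the Poisson equation, with compact support in $w$. Such a solution is unique. Indeed, the difference of two solutions solves a transport equation with the source $(E_2-E_1)\pa_wf_2$, and Gronwall's inequality applies in $L^\infty$. Hence $(f,E)$ coincides with $(f^\flat,E^\flat)$ for $t\ge3$.

Return to the original frame and time. Then \eqref{asE} and \eqref{asf} follow from \eqref{e} and Lemma \ref{scat}, and from Proposition \ref{local} for $t\le1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab}]
The function $\Phi(a,F^c)=D(c)-1+O(a)$ has a zero $c_a=c_0+O(a)$. Lemma \ref{LS} then gives $\varphi_a$. It solves the analytic equation \eqref{stat}, so it is analytic and of size $O(a)$ in a fixed strip. Hence the wave lies at distance $O(a)$ from $\mu$ in $\|\cdot\|_\ell$, and Theorem \ref{main} applies to all nearby data.

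Consider a sequence of data converging to the wave. The solutions converge uniformly on bounded time intervals. The corresponding triples $(c,\varphi,G_\infty)$ are relatively compact in $\R\times C^1\times C^0$. Since \eqref{asE} and \eqref{asf} are uniform, each limit point gives the asymptotics of the wave itself. As $a\ne0$, the first harmonic of the field forces $c=c_a$. Then $\varphi=\varphi_a$, and passing to the weak limit we get $F_\infty=F^{c_a}$.
\end{proof}

\section{Estimates for the Characteristics}

We assume \eqref{u} and fix a time $t\ge2$. The running time is now denoted by $s$, while $\lam$, $\Lambda$ and $\theta$ refer to $t$.

\subsection{Dilated Characteristics}

Fix $x$ and $p_0$, and put $p=\theta p_0$. Let $(S,Q)$ be the time and the inverse mean velocity, at the position $x-z$, on the characteristic through $(\theta t,x,p)$:
\[
\pa_zS=-Q-(\pa_xb)(x-z,Q),\qquad \pa_zQ=-\kappa(Q)\,e(S,x-z).
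\]
For $e=0$ the solution is $(S_0,p)$, where
\[
S_0=\theta(t-p_0z)-b(x,p)+b(x-z,p).
\]
Let $s$ and $s_0$ be the values of $S$ and $S_0$ at $h=0$. Then $t-s\asymp t-s_0\asymp z$.

\begin{lemma}\label{sharp}
As long as $s\ge1$,
\begin{equation}\label{dev}
\|Q-p\|\le Crs^{2-N},\qquad \|S-S_0\|\le Cr\min(z,1)\,s^{3-N}.
\end{equation}
Every convex combination $\tilde S$ of $S$ and $S_0$ satisfies $\|\tilde S^\circ\|\le R(\tilde s)$, where $\tilde s=\tilde S|_{h=0}$.
\end{lemma}
\begin{proof}
Suppose that the first bound holds on $[0,z]$ with a doubled constant. Integrating the equation for $S$ gives the second one. The explicit form of $S_0$ shows that
\begin{equation}\label{S0}
\|S_0^\circ\|\le\lam\bigl(s_0+Cr\min(z,1)\bigr).
\end{equation}
Hence $\|\tilde S^\circ\|\le\lam\tilde s+Cr\min(z,1)s^{-\delta}$. On the other hand,
\[
R(\tilde s)-\lam\tilde s=\lam_0\tilde s\,(\tilde s^{-\delta}-t^{-\delta})\ge C^{-1}\min(z,1)\,s^{-\delta}.
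\]
For small $r$ this proves the last assertion. Then $\|e(S,x-z)\|\le[e](s)$ by \eqref{comp}. Integrating the equation for $Q$ and using \eqref{e}, we recover the first bound with the original constant. The lemma follows by continuity in $z$.
\end{proof}

\subsection{The Old Part of the Solution}

Let $L\ge4$ be a large constant, and let $t\ge6L$. Split the field as
\[
e_\new(s,x)=\chi(Ls/t)\,e(s,x),\qquad e_\old=e-e_\new,\qquad u_\new=\pa_se_\new.
\]
Both parts satisfy \eqref{e}, and $u_\new$ satisfies \eqref{u}. Let $f_\old$ solve \eqref{forced} with $e_\old$ in place of $e$. For $s\ge2t/L$ it solves the frozen equation. By \eqref{Ly}, it coincides there with a function
\[
f^\sharp=F^c(H)+G(y-x,p),
\]
where $G$ is periodic in its first argument. We use this formula to define $f^\sharp$ for all $s$.

\begin{lemma}\label{oldl}
One can choose $L$ so that, for small $r$, $|\alpha|\le5$ and $s\ge2$,
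\[
|\pa^\alpha G|_\Lambda\le Cr,\qquad |\pa_{y,p}^\alpha(f_\old-f^\sharp)|_\Lambda\le Crs^{4-N},\qquad \|G-G_\infty\|_{C^5}\le Crt^{4-N}.
\]
\end{lemma}
\begin{proof}[Proof of Lemmas \ref{oldl} and \ref{scat}]
\emph{Step i)} Write
\[
f_\old=(1-\chi(s))\mu(c+w)+\chi(s)F^c(H)+g.
\]
Then $g=0$ for $s\le1$. Since $E=0$ for $s\le2$,
\[
(\pa_x+\pa_y+e_\old\pa_H)g=\Sigma:=\frac{\Sigma_0+\chi'\,(\mu(c+w)-F^c(H))}{w}-\chi e_\old\,\pa_HF^c.
\]
Consider $\Sigma$ and the two coefficients of the vector field $e_\old\pa_H$ in \eqref{Ly}. They vanish for $s\ge2t/L$. Evaluate them at $(Y,Q)\in\cA^2$ with small $Y^\circ$ and $Q^\circ$. The corresponding time is $S=QY+b(x,Q)$, and we denote its value at $h=0$ by $s\ge1$. Suppose that
\begin{equation}\label{half}
\|S^\circ\|\le R(s)/2.
\end{equation}
By \eqref{comp}, each derivative of $e_\old$ in $(y,p)$ then costs at most a factor $Cs/R(s)\le Cs^\delta$. So these three functions and their derivatives up to order six are bounded in $\cA$ by
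\begin{equation}\label{coef}
Crs^{2-N+6\delta}\le Crs^{3-N}.
\end{equation}

\emph{Step ii)} Follow the characteristic $(Y,Q)$ backwards from the point $(y+\Lambda h_1,p+\Lambda h_2)$. As long as \eqref{half} holds on the support of the coefficients, \eqref{coef} gives $\|Y^\circ\|+\|Q^\circ\|\le2\Lambda+Crs^{4-N}$. Hence
\[
\|S^\circ\|\le C_*s\lam+Crs^{5-N},
\]
where $C_*$ depends only on $p_\pm$. For $s\le2t/L$ we have $s\lam\le(2/L)^\delta R(s)$. We fix $L$ so that $C_*(2/L)^\delta\le1/4$. Then, for small $r$, \eqref{half} persists down to $s=1$.

Now differentiate the characteristic equations up to six times in $(y,p)$. The bound \eqref{coef} is integrable, so Gronwall's inequality in $\cA$ shows that these derivatives of $(Y,Q)$ are bounded. Since $g$ is the integral of $\Sigma$ along the characteristic, we get $|\pa^\alpha g|_\Lambda\le Cr$ for $|\alpha|\le6$. This contains the first estimate of Lemma \ref{oldl}. The second one follows from \eqref{coef} and
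\begin{equation}\label{tail}
G(y-x,p)-g(x,y,p)=\int_0^\infty(\Sigma-e_\old\pa_Hg)(x+z,y+z,p)\,dz.
\end{equation}

\emph{Step iii)} Repeat the argument with the full field $e$ and with $\Lambda=0$. Condition \eqref{half} is then trivial. Formula \eqref{tail} now defines $G_\infty$ and proves Lemma \ref{scat}, including five derivatives in $(y,p)$. Finally, $f=f_\old$ for $s\le t/L$. Comparing both functions with their limits at $s=t/L$ gives the bound for $G-G_\infty$.
\end{proof}

\section{Time Decay of the Current}

It remains to prove Proposition \ref{key}. We need an elementary bound.

\begin{lemma}\label{osc}
Let $B(\vartheta,p_0)\in\cA$ be $2\pi$-periodic with zero mean in $\vartheta$, and smooth in $p_0$ with support in $[p_-,p_+]$. Then, for every $n$,
\[
\Bigl\|\int B(t/p_0,p_0)\,dp_0\Bigr\|\le C_nt^{-n}\max_{i\le n}\sup\|\pa_{p_0}^iB\|.
\]
\end{lemma}
\begin{proof}
Let $B_1$ be the primitive of $B$ in $\vartheta$ with zero mean. Integration by parts replaces $B$ by $t^{-1}\pa_{p_0}(p_0^2B_1)$. We do this $n$ times.
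\end{proof}

The substitution $p=\theta p_0$ gives
\begin{equation}\label{j}
j(\theta t,x)=\int f(\theta t,x,p)\,\frac{\theta\,dp_0}{|\kappa(p)|}.
\end{equation}
Thus bounds in $\cA$ along the dilated characteristics yield bounds for $[j](t)$. Below, $O(\cdot)$ refers to the norm $[\,\cdot\,](t)$. In Steps i)--v) we assume that $t\ge6L$, and the constants may depend on $L$.

\medskip\noindent
\emph{Step i) Linearization in the new field.} Subtracting the equations for $f$ and $f_\old$, we obtain
\[
f(\theta t,x,p)=f^\sharp(\theta t,x,p)-\int_0^\infty(e_\new\,\pa_Hf_\old)(S,x-z,Q)\,dz.
\]
Only $s\asymp t$ and $z\le Ct$ contribute. On the frozen characteristic $(S_0,p)$ the coordinate $y$ equals
\begin{equation}\label{Y0}
Y_0=t/p_0-z-b(x,p)/p.
\end{equation}
Hence $\|Y_0^\circ\|$ and $\|p^\circ\|$ are at most $\Lambda/4$. By \eqref{dev}, the true characteristic differs from the frozen one by at most $Crt^{3-N}\le\Lambda/4$ in the coordinates $(y,p)$. So Lemma \ref{oldl} applies on both characteristics and between them. By \eqref{Ly}, the function $\pa_Hf_\old$ and its gradient in $(y,p)$ have norms at most $Ct$ there.

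Now replace $(S,Q)$ by $(S_0,p)$, and $f_\old$ by $f^\sharp$. By Lemma \ref{sharp} and the mean value theorem, the factor $e_\new$ changes by at most $Cr^2t^{3-2N}$. The second factor changes by at most $Crt^{5-N}$. After integration in $z$, the total error is at most $Cr^2t^{7-2N}\le Cr^2t^{-N-2}$.

Write $f^\sharp=F(H)+G^*(y-x,p)$, where $G^*$ has zero mean in its first argument. By \eqref{resp},
\begin{equation}\label{split}
\Pi j=K_F*u_\new+\Pi j_1-\Pi j_2+O(r^2t^{-N-2}).
\end{equation}
Here $j_1=\int G^*dH$, and $j_2$ is obtained by inserting
\[
\int_0^\infty(e_\new\pa_HG^*)(S_0,x-z,p)\,dz
\]
in \eqref{j} in place of $f$.

\medskip\noindent
\emph{Step ii) The free term.} By \eqref{Y0}, the first argument of $G^*$ along the frozen characteristic is $t/p_0-x-b(x,p)/p$. Replace $t/p_0$ by $\vartheta$ in this argument and apply Lemma \ref{osc}. By \eqref{comp} and Lemma \ref{oldl}, each derivative in $p_0$ costs at most $C\Lambda^{-1}\le Ct^\delta$. Therefore $j_1=O(rt^{-N-3})$.

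\medskip\noindent
\emph{Step iii) The echo term.} In the same way,
\[
j_2(\theta t,x)=\int_0^{Ct}\!\!\int e_\new(S_0,x-z)\,B_z(t/p_0,p_0)\,dp_0\,dz,
\]
where $B_z$ has zero mean in $\vartheta$, and $\|\pa_{p_0}^nB_z\|\le C_nrt^{1+\delta n}$.

Put $R=R(s_0)=\lam s_0(t/s_0)^\delta$. Since $s_0\asymp t$, the bound \eqref{S0} implies, for small $r$,
\begin{equation}\label{gain}
\|S_0^\circ\|\le R\,e^{-\gamma z/t}
\end{equation}
with a constant $\gamma>0$. We expand
\[
e_\new(S_0,x-z)=\sum_{k\ge0}\frac{(S_0^\circ)^k}{k!}\,\pa_s^ke_\new(s_0,x-z)=U_{\rm low}+U_{\rm high},
\]
where $U_{\rm low}$ contains the terms with $k\le k_*:=t^{5/(1+\si)}$.

For the high part, \eqref{prod} and \eqref{gain} give
\[
\|U_{\rm high}\|\le R\,k_*^{-\si}e^{-\gamma k_*z/t}\,[u_\new](s_0).
\]
Its contribution to $j_2$ is at most $Cr^2t^{3-N}k_*^{-1-\si}=Cr^2t^{-N-2}$.

For the low part, note that all derivatives of $s_0$ in $p_0$ are at most $Cz$. Those of $S_0^\circ$ vanish at $h=0$ and have norms at most $C\lam z$. Apply $\pa_{p_0}^n$ to the term of order $k$. Consider the resulting terms in which $e_\new$ receives $i$ further derivatives and $i'$ factors $S_0^\circ$ are differentiated, so that $i+i'\le n$. By \eqref{prod} and \eqref{gain}, their norm is at most
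\[
C_n\,\frac{R^{k+i}|\pa_s^{k+i}e_\new|}{(k+i)!^\si}\,\Bigl(\frac{(k+n)^\si z}{R}\Bigr)^{i}\Bigl(\frac{kz}t\Bigr)^{i'}e^{-\gamma kz/t}.
\]
Since $z\le Ct$, the exponential absorbs all powers of $(k+n)z/t$. Summing over $k\le k_*$ we get
\[
\|\pa_{p_0}^nU_{\rm low}\|\le C_nrt^{1-N}\bigl(k_*^{\si-1}t^\delta\bigr)^n.
\]
By Lemma \ref{osc}, the contribution to $j_2$ is at most $C_nr^2t^{3-N}(k_*^{\si-1}t^{\delta-1})^n$. The bracket is a negative power of $t$ by \eqref{delta}. Taking $n$ large, we conclude that $j_2=O(r^2t^{-N-2})$.

\medskip\noindent
\emph{Step iv) The mean term.} The profile $F$ satisfies the assumption of Lemma \ref{ker}. For $\tau\ge t/2$, that lemma bounds $\kn{K_F}$ and $\kn{K_0}$ by any negative power of $\tau$. The function $u-u_\new$ is supported in $s\le t/2$. So \eqref{split} becomes
\begin{equation}\label{red}
u+\Pi j=u+K_F*u+O(r^2t^{-N-2}+rt^{-N-3}).
\end{equation}

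\medskip\noindent
\emph{Step v) The secular terms.} For a kernel $K$ put $K^{(1)}(\tau)=-\int_\tau^\infty K$ and $K^{(2)}=(K^{(1)})^{(1)}$. Then $\kn{K^{(1)}}(\tau)\le C\int_\tau^\infty\kn K$. Hence these kernels obey the bounds of Lemma \ref{ker}, with the loss of one and two powers of $\tau$.

Let $A_0^F=I+\int K_F\,d\tau$ and $A_1^F=\int K_F^{(1)}d\tau$ be the operators associated with $(F,\varphi)$. Insert the ansatz \eqref{ans} and integrate by parts in $\tau$. Since $\dot\xi_2=\xi_1$ for $t\ge3$,
\begin{align*}
u+K_F*u={}&(q+W*q)+K_F*(q+W*q)+K_F^{(1)}*V\dot\xi_1\\
&+(A_0^FV+A_1^FVM)\xi_1+A_0^FVM\xi_2\\
&+K_F^{(2)}*VM\ddot\xi_2.
\end{align*}
The functions $q$, $W*q$, $\dot\xi_1$ and $\ddot\xi_2$ have norms at most $Crs^{-N-2}$ at time $s$. We estimate the convolutions by \eqref{conv}, splitting the integral at $\tau=t/2$.

If $(K_F,V)$ is replaced by $(K_0,I)$, the first line equals $q$, by Lemma \ref{res} and because the homogeneous operator $A(0)$ vanishes on $X_1$. The error of this replacement is $O(r^{4/3}t^{-N-2}+rt^{-N-3})$. The third line satisfies the same bound, because $\|M\|\le r^{1/3}$. The second line equals $m+O(r^2t^{4-2N})$, because $\|F-F_\infty\|_{C^1}\le Crt^{4-N}$. Finally, $\tilde m=m$ and $j_0=0$ for $t\ge3$. Together with \eqref{red}, this gives
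\begin{equation}\label{large}
[\cR](t)\le C\,(r^{4/3}+r/t)\,t^{-N-2},\qquad t\ge6L.
\end{equation}

\medskip\noindent
\emph{Step vi) Bounded times.} Given $\eta$, choose $t_1\ge6L$ with $C/t_1\le\eta/2$, where $C$ is the constant in \eqref{large}. Let $2\le t\le t_1$. The constants may now depend on $t_1$.

We use the coordinates of Section 4 with zero potential, so that $b=0$ and $E$ takes the place of $e$. On this time interval $E$ satisfies \eqref{e}, so Lemma \ref{sharp} applies. We have
\[
f(\theta t,x,p)=F^c+\int_0^\infty\bigl(w^{-1}\Sigma_0-E\,\pa_HF^c\bigr)(S,x-z,Q)\,dz.
\]
The source contributes $O(\ve)$. Replacing $(S,Q)$ by $(S_0,p)$ in the second term costs $O(r^2)$. By \eqref{resp} and Lemma \ref{ker},
\[
\Pi j=K_0*u+O(r^{3/2}+\ve).
\]
Further, $u=q+W*q+\xi_1+O(r^{4/3})$, so $u+K_0*u=q+O(r^{4/3})$ by Lemma \ref{res}. Also $\|A_0V\|+\|M\|\le Cr^{1/3}$, so $\tilde m=O(r^{4/3})$. Hence $\cR=O(r^{4/3}+\ve)$ for $t\le t_1$. For small $r$, this bound and \eqref{large} prove Proposition \ref{key}.\qed

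\appendix
\section{Appendix: Local Gevrey Bounds}

Here we prove Proposition \ref{local}. Let $g=f-\mu$, and let
\[
Y(t,l)=\sum_{|\alpha|\le n}\frac{l^{|\alpha|}\,\|\pa_{x,v}^\alpha g(t)\|_\infty}{\alpha!\,|\alpha|!^{\si-1}}.
\]
While the support of $g$ stays in a fixed interval, the same sum for $E$ is at most $CY$. Differentiate the equation
\[
(\pa_t+v\pa_x+E\pa_v)g=-E\mu'
\]
and integrate along its characteristics. In the commutator with $E\pa_v$ use the inequality $i!\,(k+1)!\le(i+k)!$, valid for $i\ge1$. For small $l$ this gives
\[
\pa_tY\le C(l+Y)\,\pa_lY+CY,
\]
with $C$ independent of $n$. Take $l(t)=l_0e^{-2Ct}$ with a small $l_0$. A continuity argument gives $Y(t,l(t))\le C'\ve$ for $0\le t\le1$. In particular, the support moves by $O(\ve)$. Now let $n\to\infty$.

For the time derivatives, fix $t$ and consider the formal series
\[
Z(l',l)=\sum_{k,\alpha}\frac{(l')^k\,l^{|\alpha|}\,\|\pa_t^k\pa_{x,v}^\alpha g(t)\|_\infty}{k!\,\alpha!\,(k+|\alpha|)!^{\si-1}}.
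\]
By the equation, $\pa_{l'}Z$ is majorized coefficientwise by $C(1+l+Z)\pa_lZ+CZ_\mu Z$. Here $Z_\mu(l)$ is the analogous convergent series for $\mu'$, and $Z(0,l)=Y(t,l)$. So $Z$ is majorized by the solution of the corresponding analytic Cauchy problem. By the Cauchy--Kovalevskaya theorem, that solution converges in a fixed neighborhood of the origin. It is $O(\ve)$ there, because it depends analytically on its data and vanishes with them.\qed

\end{document}
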